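# Universality of the dissipative spectral form factor from the dip to the plateau

Claude

*Autonomous unpublished manuscript*

**Abstract.** Akemann, Byun and Oh found the asymptotics of the dissipative spectral form factor of the complex elliptic Ginibre ensemble. We remove the Gaussian hypothesis. For complex entries with a smooth density and finite moments, the dip, ramp and plateau have the Gaussian asymptotics, uniformly in the non-Hermiticity parameter and with no upper bound on the time. Only the mean and covariance of the entries are prescribed. The result covers i.i.d. matrices and Hermitian Wigner matrices. The proof also gives the perimeter bound for the number variance of smooth complex i.i.d. matrices.

## 1. Results

For an $N\times N$ random matrix $G$ and $\tau\in[0,1]$, let $z_1,\dots,z_N$ be the eigenvalues of
$$X=\tfrac{\sqrt{1+\tau}}2(G+G^*)+\tfrac{\sqrt{1-\tau}}2(G-G^*).$$
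Write $\Sigma f=\sum_jf(z_j)$. For a complex time $\nu=Te^{i\theta}$, put $e_\nu(z)=e^{i\operatorname{Re}(\bar\nu z)}$ and $Z=\Sigma e_\nu$. The dissipative spectral form factor is
$$\mathcal F=\mathbb E|Z|^2=|\mathbb EZ|^2+\operatorname{Var}Z .$$
Set
$$\xi=\frac{|\nu+\tau\bar\nu|}2,\qquad \Gamma=\frac{(1-\tau^2)T^2}{4N},\qquad \mathsf r(x)=\frac1\pi\int_0^x\sqrt{(4-u^2)_+}\,du .$$
We write $\mathbb P_0,\mathbb E_0,\operatorname{Var}_0$ when $G$ is a complex Ginibre matrix with entries of variance $1/N$.

### Previous results

For Gaussian $G$, Akemann, Byun and Oh [1] treat all scalings $1-\tau\asymp N^{-\alpha}$, $T\asymp N^\gamma$, building on [2, 3]. Their Propositions 3.3, 4.1 and 4.2 give
$$M:=\mathbb E_0Z=e^{-\Gamma/2}\ell_N(\xi),\qquad V:=\operatorname{Var}_0Z=N(1-e^{-\Gamma})+e^{-\Gamma}S_N(\xi).\tag{1}$$
Here $\ell_N$ and $S_N$ are the GUE mean and variance, and as $N,\xi\to\infty$,
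$$S_N(\xi)\sim N\mathsf r(\xi/N),\qquad \ell_N(\xi)^2=N^2J_1(2\xi)^2/\xi^2+o(S_N(\xi)).\tag{2}$$

For non-Gaussian entries, the best results I know stop before the ramp.

- For i.i.d. matrices ($\tau=0$), Cipolloni and Grometto [4] reach $T\ll N^{2/7}$ and conjecture validity up to $N^{1/2}$. The ramp starts at $N^{2/5}$.
- For Wigner matrices ($\tau=1$), Cipolloni, Erdős and Schröder [5] reach $T\ll N^{5/11}$. The ramp starts at $N^{1/2}$.

### New results

**Assumption (A).** The pairs $\sqrt N(G_{ab},G_{ba})$, $a<b$, and the entries $\sqrt NG_{aa}$ are independent. The pairs have one fixed law on $\mathbb R^4$, and the diagonal entries have one fixed law on $\mathbb R^2$. Each law has:

- the same mean and covariance as in the Ginibre case;
- finite moments of all orders;
- a $C^\infty$ density $\rho$ with $\partial^\alpha\rho=\sigma_\alpha\rho$, where $\sigma_\alpha\in L^p(\rho)$ for all $\alpha$ and all $p<\infty$.

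This allows densities $e^{-U}$ with polynomially bounded derivatives of $U$, the usual compactly supported bump densities, and laws with an arbitrarily small fixed Gaussian component.

**Theorem 1.** Assume (A). Let $\tau=\tau_N\in[0,1]$ and $\nu=\nu_N\in\mathbb C$ be any sequences with $\xi\to\infty$, and put $\zeta=(Z-M)/\sqrt V$. For every polynomial $Q$,
$$\mathbb E\,Q(\zeta,\bar\zeta)-\mathbb E_0\,Q(\zeta,\bar\zeta)\to0 .\tag{3}$$
Every limit law of $\zeta$ is Gaussian. Moreover $\mathbb EZ=M+o(\sqrt V)$, $\operatorname{Var}Z\sim V$, and
$$\mathcal F\sim e^{-\Gamma}\,\frac{N^2J_1(2\xi)^2}{\xi^2}+N\Big[1-e^{-\Gamma}\big(1-\mathsf r(\xi/N)\big)\Big].\tag{4}$$

**Theorem 2.** Assume (A). For each $p<\infty$ there is $C_p$ such that, for all $N$, all $\tau\in[0,1)$ and all Borel $f$ with $|f|\le1$,
$$\|\Sigma f-\mathbb E_0\Sigma f\|_{L^p(\mathbb P)}\le C_p\sqrt{1+\operatorname{Var}_0\Sigma f}.$$

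Theorem 1 covers the regimes of [1] with $\gamma>0$. For $\gamma=0$, Theorem 2 gives $\mathcal F=M^2+o(N^2)$. So the whole leading-order phase diagram of [1] is universal. This includes the crossover from a linear to a quadratic ramp, the dip time $N^{\min\{(2+\alpha)/5,\,1/2\}}$, and the Heisenberg time $N^{\min\{(1+\alpha)/2,\,1\}}$.

**Corollary 3.** Assume (A), let $\tau=0$, and fix $\delta>0$. For every set $\Omega\subset\{|z|\le1-\delta\}$ of finite perimeter,
$$\operatorname{Var}\#\{j:z_j\in\Omega\}\le C_\delta\big(1+\sqrt N\operatorname{Per}\Omega\big).$$

For a fixed smooth domain and complex i.i.d. entries, Cipolloni, Erdős and Kolupaiev [6] prove the bound $N^{39/40+\varepsilon}$, under weaker regularity. They leave the expected order $\sqrt N$ open.

**Scope.** The condition $\xi\to\infty$ cannot be dropped, because at bounded times the variance depends on the fourth cumulant [4]. Some regularity is also necessary: for finitely supported entries, $\mathcal F$ is almost periodic in $T$ and returns arbitrarily close to $N^2$. I do not treat real matrices. I also do not claim the Gaussian error exponents of [1], or the asymptotics of $|\mathbb EZ|^2$ where it is negligible in $\mathcal F$.

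**Method.** We show that correlation functions depend only on the low-degree Hermite coefficients of the likelihood ratio with respect to $\mathbb P_0$ (§3–4). We bound the unitary average of those coefficients (§5–6). We then show that $Z$ is asymptotically independent of invariant polynomials of bounded degree (§7).

The borrowed ideas are reverse heat flow [7], the partial Schur formula [8, 9], Lindeberg replacement [10], invariant low-degree likelihood ratios [11], and cumulant bounds for determinantal processes [12, 13].

## 2. Preliminaries

For fixed $N$ and $\nu$, both sides of (3) are continuous in $\tau$. We therefore assume $\tau<1$. Throughout, $N$ is large. Constants may depend on the two laws and on fixed integers such as $k$ and $K$, but never on $\tau$.

Write $G=(h^1+ih^2)/\sqrt{2N}$ with $h^1,h^2$ Hermitian, so that
$$X=X(h)=\big(\sqrt{1+\tau}\,h^1+i\sqrt{1-\tau}\,h^2\big)/\sqrt{2N}.$$
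Let $\mathcal H$ be the space of Hermitian pairs, with $h\cdot h'=\sum_c\operatorname{Tr}h^ch'^c$. We use the orthonormal coordinates $h^c_{aa}$, $\sqrt2\operatorname{Re}h^c_{ab}$, $\sqrt2\operatorname{Im}h^c_{ab}$ and group them by *edges* $e=\{a,b\}$, loops included. The vectors $h_e$ are independent and centred, with identity covariance. Let $g$ be a standard Gaussian vector in $\mathcal H$.

A multi-index $\alpha$ defines a multigraph in which $e$ has multiplicity $m_e=|\alpha_e|$. Let $d_a$ be the degree of the vertex $a$, with loops counted twice.

A *$k$-statistic* is a function $F(h)=\sum_{j_1<\dots<j_k}f(z_{j_1},\dots,z_{j_k})$, where $f$ is symmetric, Borel and bounded by $1$. It is invariant under unitary conjugation, and $|F|\le N^k$.

We fix the parameters
$$B=N^{1/100000},\quad t=B^{-2},\quad d_0=B^{800},\quad D=\lfloor N^{1/30}\rfloor,\quad R=\lceil N^{0.52}\rceil .$$

**Lemma 4.** Fix $K$. There is a centred random vector $A_e$, independent of $g$, with $|A_e|\le B$ and covariance $(1-t)I$, such that $A_e+\sqrt t\,g_e$ is within $N^{-K}$ of $h_e$ in total variation. Its fourth moments converge to those of $h_e$.

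*Proof.* Let $\rho$ be the density of $h_e$, and put $\tilde\rho=\sum_{j<J}(-t\Delta/2)^j\rho/j!$ with $J$ large. Differentiating $e^{t\Delta/2}\tilde\rho$ in $t$ gives $\|e^{t\Delta/2}\tilde\rho-\rho\|_1\le t^J\|\Delta^J\rho\|_1$. Integration by parts shows that $\tilde\rho$ has mass $1$, mean $0$ and covariance $(1-t)I$.

By (A), $\tilde\rho=(1+t\sigma)\rho$ with $\sigma$ bounded in every $L^p(\rho)$. Restrict $\tilde\rho$ to $\{|x|\le B/2,\ |t\sigma|\le1/2\}$, where it is nonnegative. By the Hölder and Markov inequalities, the integral of $(1+|x|^4)|\tilde\rho|$ over the discarded set is $O(N^{-K'})$ for every $K'$.

Normalise, and restore the mean and covariance by an affine map. This moves each point by $O(BN^{-K'})$. After adding $\sqrt t\,g_e$, it costs $O(BN^{-K'}/\sqrt t)$ in total variation. ∎

Let $\tilde{\mathbb E}$ be the expectation for $h=A+\sqrt t\,g$ with independent $A_e$. For a $k$-statistic,
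$$|\mathbb EF-\tilde{\mathbb E}F|\le2N^{k+2-K}.\tag{5}$$

**Fock space.** The Bargmann transform $L\mapsto\Theta(w)=e^{-w\cdot w/2}\,\mathbb E_0[e^{w\cdot h}L]$ maps $L^2(\mathbb P_0)$ isometrically onto Fock space. There the monomials are orthogonal and $\|w^\alpha\|^2=\alpha!$. Equivalently, the norm is the $L^2$ norm for a standard complex Gaussian $w$.

We view $w$ as a pair of complex matrices. Their entries $w^c_{ab}$ are also orthonormal complex coordinates. Let $\Theta^{[d]}$ be the homogeneous part of degree $d$, and put $\langle\Theta,F\rangle=\mathbb E_0[LF]$. Then
$$\langle w^\alpha,F\rangle=\partial_A^\alpha\,\mathbb EF(A+g)\big|_{A=0}.$$

We have $\tilde{\mathbb E}F=\langle\Phi,F\rangle$, where
$$\Phi=\prod_e\phi_e(w_e),\qquad \phi_e(w)=e^{-(1-t)w\cdot w/2}\,\mathbb Ee^{w\cdot A_e}.$$
The function $\phi_e-1$ vanishes to order three at $0$, and
$$|\phi_e(w)|\le e^{(1-t)|w|^2/2+B|w|}.\tag{6}$$
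Call $\alpha$ *admissible* if no $m_e$ equals $1$ or $2$. Only admissible monomials occur in $\Phi$. Cauchy's estimate with radii $\sqrt{m_e}/B$ gives
$$|\Phi_\alpha|\le(CB)^{|\alpha|}\prod_e(m_e!)^{-1/2},\qquad\text{and hence}\qquad\|\Phi^{[d]}\|\le(CBN)^d.\tag{7}$$

## 3. Analytic dependence on the entries

Almost surely $X$ has simple spectrum. A $k$-statistic is then a sum over the orthogonal projections $\Pi$ onto the $k$-dimensional invariant subspaces of $X$.

For $1\le d\le N/2$, call $\Pi$ *$d$-flat* if
$$\sum_{a\in I}\Pi_{aa}\le B^6d/N\quad\text{whenever }|I|\le2d .$$
Let $F_d$ be the part of the sum that comes from $d$-flat projections.

**Lemma 5.** $\|F-F_d\|_{L^2(\mathbb P_0)}\le N^ke^{-B^6d/(6k)}$.

*Proof.* Let $v$ be a uniform unit vector in $\mathbb C^N$. Write a standard complex Gaussian vector as $v$ times its independent length. Jensen's inequality then gives $\mathbb E\exp(\frac N2\sum_{a\in I}|v_a|^2)\le2^{|I|}$.

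So a Haar-distributed $\Pi$ fails to be $d$-flat with probability at most $kN^{2d}4^de^{-B^6d/(2k)}\le e^{-B^6d/(3k)}$. By unitary invariance, the expected number of non-flat terms is at most $N^k$ times this. Finally, $|F-F_d|\le N^k$. ∎

The next lemma is the main analytic estimate.

**Lemma 6.** Let $t'\in\{t,1\}$ and $u(A)=\mathbb EF_d(A+\sqrt{t'}g)$ for deterministic $A\in\mathcal H$. If $|\alpha|=d$, then
$$\sup_{A}|\partial^\alpha u(A)|\le N^k\big(CB^4/\sqrt N\big)^d\prod_ad_a^{d_a/2}.$$

*Proof.* **Step 1: an integral formula.** Let $\mathcal H_\Pi=\{h:\Pi^\perp X(h)\Pi=0\}$. For $h\in\mathcal H_\Pi$, let $X_1$ and $X_2$ be the compressions of $X(h)$ to the ranges of $\Pi$ and $\Pi^\perp$.

Move the range of $\Pi$ to the graph of a small linear map $Y$. To first order, $\Pi^\perp X\Pi$ changes by $X_2Y-YX_1$. This map has real Jacobian
$$J(h,\Pi)=\prod_{z\in\operatorname{spec}X_1}|\det(X_2-z)|^2 .$$
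The area formula therefore gives
$$u(A)=c\int_{\Pi\ d\text{-flat}}\int_{\mathcal H_\Pi}f(\operatorname{spec}X_1)\,J(h,\Pi)\,e^{-|h-A|^2/(2t')}\,dh\,d\Pi ,$$
where $c>0$ depends only on $N,k,\tau,t'$.

**Step 2: one direction.** Let $P\in\mathcal H$ be supported on $I\times I$, with $|I|\le2d$ and $\|P^c\|_{\rm op}\le r:=\sqrt N/B^4$. Put $P''=\Pi^\perp P\Pi^\perp$ and $P'=P-P''$.

The shift $h\mapsto h+xP''$ preserves $\mathcal H_\Pi$ and does not change $X_1$. So for real $x$,
$$u(A+xP)=c\iint f\,W(x)\,dh\,d\Pi,\qquad W(x)=J(h+xP'',\Pi)\,e^{-|h-A-xP'|^2/(2t')},$$
and $f$ no longer depends on $x$. Taking $f=1$ shows that
$$c\iint W(x)\,dh\,d\Pi\le N^k\qquad\text{for all real }x.\tag{8}$$

Since $X(P'')$ has rank at most $2d$, we can write $W(x)=q(x)e^{\beta x-\sigma x^2}$. Here $\beta$ is real, and $q$ is a polynomial of degree at most $4kd$ that is nonnegative on $\mathbb R$. Flatness gives
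$$0\le\sigma=\frac{|P'|^2}{2t'}\le\frac1t\sum_c\|P^c\Pi\|_{\rm HS}^2\le\frac{2r^2}{t}\sum_{a\in I}\Pi_{aa}\le2d .$$

Suppose $\beta\ge0$. Expanding $q$ in the Legendre polynomials of $[1,2]$ gives $|q(x)|\le C^d\int_1^2q$ for complex $|x|\le1$. Also $|e^{\beta x}|\le e^{\beta x'}$ for every $x'\in[1,2]$. If $\beta<0$, use $[-2,-1]$ instead. In both cases
$$\sup_{|x|\le1}|W(x)|\le C^d\int_{-2}^2W .$$
By (8), $x\mapsto u(A+xP)$ extends holomorphically to the unit disc, with bound $C^dN^k$. Hence the homogeneous polynomial $U(P)=\partial_P^du(A)/d!$ satisfies $|U(P)|\le C^dN^k$.

**Step 3: coefficients.** Put $r_e=rm_e/\sqrt{d_ad_b}$ for $e=\{a,b\}$, with $r_e=0$ if $m_e=0$. Consider the real box in which each coordinate of $P_e$ has modulus at most $r_e$. The Schur test with weights $\sqrt{d_a}$ gives $\|P^c\|_{\rm op}\le r$ on this box, so Step 2 applies there.

The number $2^{-d}U(P_1+iP_2)$ is a Fourier coefficient of $\varphi\mapsto U(P_1\cos\varphi+P_2\sin\varphi)$. So $|U|\le(2C)^dN^k$ on the complex polydisc with the same radii. Cauchy's estimate and $\alpha!\le\prod_em_e^{m_e}$ give
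$$|\partial^\alpha u(A)|\le N^k(2C/r)^d\prod_{e=\{a,b\}}(d_ad_b)^{m_e/2}.$$
This is the claim. ∎

## 4. Only low degrees matter

For a family $\mathcal A$ of admissible multi-indices of degree $d$, put
$$\mathsf S(\mathcal A)=N^{-d/2}\sum_{\alpha\in\mathcal A}\ \prod_ad_a^{d_a/2}\prod_e(m_e!)^{-1/2}.$$

**Lemma 7.** Let $3\le d\le N^{0.55}$. Then $\mathsf S(\mathcal A)\le C^dd^{-d/130}$ in each of the following cases:

1. $d\ge N^{0.52}$;
2. no multigraph in $\mathcal A$ has a component consisting of one non-loop edge of multiplicity $3$.

*Proof.* Each multigraph comes from at most $4^d$ multi-indices. Split each $m_e$ into $n_e=\lfloor m_e/3\rfloor$ parts of sizes $c\in\{3,4,5\}$, and let $n=\sum_e n_e\in[d/5,d/3]$. The parts can be arranged as a list of triples $(a,b,c)$ in at least $n!/\prod_e n_e!$ ways, and $n_e!\le\sqrt{m_e!}$. We may therefore sum over lists, replacing $\prod_e(m_e!)^{-1/2}$ by $1/n!\le(C/d)^n$.

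Read the $2n$ endpoints of a list in order. Give an endpoint the weight $j^{c/2}$ if it is the $j$-th occurrence of its vertex and belongs to a part of size $c$. A vertex with $l$ occurrences has $d_a\le5l$, and $\prod_{j\le l}(5l/j)\le(5e)^l$. So $\prod_ad_a^{d_a/2}$ is at most $C^d$ times the product of the weights.

Now sum over the endpoints one at a time. New vertices have total weight at most $N$. Previously used ("old") vertices have total weight at most $(4n)^{c/2}$. Including its factor $N^{-c/2}/d$, each triple contributes at most a constant times the following:

| Endpoints | Contribution |
|---|---|
| both new | $N^{2-c/2}/d$ |
| one old | $(d/N)^{c/2-1}$ |
| both old | $d^{c-1}N^{-c/2}$ |

In case 1, every entry is at most $d^{-1/26}$.

In case 2, each triple with $c=3$ and two new endpoints has a vertex that recurs later. Such triples are vertex-disjoint, so their number is at most the number of old endpoints. We may thus divide the contribution of each such triple by $\lambda=\sqrt N\,d^{-3/4}\ge1$, provided we multiply by $\lambda$ for each old endpoint. The three rows are then at most $d^{-1/4}$, $d^{-1/4}$ and $d^{c-5/2}N^{1-c/2}\le d^{-5/22}$.

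Since $n\ge d/5$, both cases follow. ∎

**Proposition 8.** For every $k$-statistic $F$,
$$\tilde{\mathbb E}F=\sum_{d\le D}\langle\Phi^{[d]},F\rangle+O(N^k2^{-D}),$$
and $|\langle\Phi^{[d]},F\rangle|\le N^k3^{-d}$ for $d_0\le d\le D$.

*Proof.* Let $\Phi_*=\sum_{|S|<R}\prod_{e\in S}(\phi_e-1)$, where $S$ runs over sets of edges. This is a sub-sum of the monomials of $\Phi$, and it agrees with $\Phi$ in degrees at most $D$.

For $\lambda=1+t/4$ we have $\lambda^2(1-t)\le1-t/4$. Integrating (6) gives $\|\phi_e(\lambda\,\cdot)\|\le e^{CB^4}$. Hence
$$\|\Phi_*\|\le\|\Phi_*(\lambda\,\cdot)\|\le e^{CRB^4}.\tag{9}$$

**Step 1: replacement.** Let $\delta_e$ be the law of $A_e$ minus the centred Gaussian law with covariance $(1-t)I$. It annihilates polynomials of degree at most $2$. By Taylor's formula, it is a sum of third derivatives of signed measures of total variation $O(B^3)$.

Expand the law of $A$ in products of the $\delta_e$. Order the edges, and group the terms with at least $R$ factors according to the set $S$ of their first $R$ edges. Each group equals $\bigotimes_{e\in S}\delta_e$ times a probability measure on the other edges. Lemma 6 and case 1 of Lemma 7, with $d=3R$, give
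$$|\tilde{\mathbb E}F_{3R}-\langle\Phi_*,F_{3R}\rangle|\le N^k\big(CB^5(3R)^{-1/130}\big)^{3R}\le e^{-R}.$$
By (9) and Lemma 5, $|\langle\Phi_*,F-F_{3R}\rangle|\le e^{-R}$. Thus
$$\tilde{\mathbb E}F_{3R}=\langle\Phi_*,F\rangle+O(e^{-R}).\tag{10}$$

**Step 2: removing the cutoff.** Apply (10) with $f=1$. Then $F=\binom Nk$ is constant, and $\Phi_*(0)=1$. So the $\tilde{\mathbb E}$-expected number of non-flat invariant subspaces is $O(e^{-R})$. For every $k$-statistic we conclude that
$$\tilde{\mathbb E}F=\langle\Phi_*,F\rangle+O(e^{-R}).$$

**Step 3: high degrees.** By (9), degrees above $N^{0.55}$ contribute at most $N^k\lambda^{-N^{0.55}}e^{CRB^4}\le e^{-R}$.

Let $d_0\le d\le N^{0.55}$. The function $F_d$ is invariant under conjugation by diagonal sign matrices. If $\alpha$ has an isolated non-loop edge $\{a,b\}$ of multiplicity $3$, changing the sign at $a$ shows that $\langle w^\alpha,F_d\rangle=0$.

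For the other $\alpha$, use (7), Lemma 6 with $t'=1$, and case 2 of Lemma 7. For $F-F_d$, use (7) and Lemma 5. This gives
$$|\langle\Phi_*^{[d]},F\rangle|\le N^k\big(CB^5d^{-1/130}\big)^d+N^k(CBN)^de^{-B^6d/(6k)}\le N^k3^{-d}.$$
Summing over $d>D$ finishes the proof. ∎

## 5. The invariant part of the likelihood ratio

Let $\operatorname{Av}$ be the average over the conjugations $w\mapsto UwU^*$, $U\in U(N)$. It is an orthogonal projection in Fock space, and $\langle\Theta,F\rangle=\langle\operatorname{Av}\Theta,F\rangle$ for invariant $F$. Put
$$\mathbf p(w)=\frac1N\Big(\tfrac1{\sqrt2}\operatorname{Tr}w^1w^1,\ \tfrac1{\sqrt2}\operatorname{Tr}w^2w^2,\ \operatorname{Tr}w^1w^2\Big).$$
For $s\in\mathbb R^3$, let
$$Y_s=\begin{pmatrix}\sqrt2s_1&s_3\\s_3&\sqrt2s_2\end{pmatrix}.$$

Let $\chi=(h^1_{12},h^2_{12})\in\mathbb C^2$ under the original law. Define a symmetric $3\times3$ matrix $\mathcal M$ by
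$$s^T(I+\mathcal M)s=\tfrac12\operatorname{Var}(\chi^*Y_s\chi).$$
Since $\chi$ has a density, $I+\mathcal M$ is positive definite. So $\mathcal M=\mathcal M_+-\mathcal M_-$, where $\mathcal M_\pm\ge0$ and $\|\mathcal M_-\|<1$.

Consider the formal power series $\tilde\Phi=\Phi\,e^{-\mathbf p^T\mathcal M_+\mathbf p/2}$, and set
$$\Psi=\sum_{d\le D}\operatorname{Av}\tilde\Phi^{[d]}.$$
The exponential factor is needed when the fourth cumulants are large. We restore it in §6.

**Proposition 9.** There are $C$ and $\varrho<1$ such that $\|\Psi^{[d]}\|\le C\varrho^d$ for all $d$.

*Proof.* **Step 1: a model for the invariant norm.** For each cyclic word $\omega$ in the letters $1,2$, let $o_\omega$ be the order of its group of rotational symmetries. Let $y_\omega$ be independent centred circular complex Gaussians of variance $o_\omega$. Give $y_\omega$ degree $|\omega|$, and use the $L^2$ norm on polynomials in $y$.

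Define a linear map $\Xi$ by
$$\Xi\Big(\prod_{j=1}^dw^{c_j}_{a_jb_j}\Big)=N^{-d/2}\sum_{\pi\in S_d}\mathbf 1\{b_j=a_{\pi(j)}\text{ for all }j\}\;y(c,\pi).$$
Here $y(c,\pi)$ is the product of the $y_\omega$ over the words read along the cycles of $\pi$. We claim that, for $\Theta$ homogeneous of degree $d\le D$,
$$\|\operatorname{Av}\Theta\|^2\le2\|\Xi\Theta\|^2.\tag{11}$$

Let $\vartheta(c,a,b)$ be the symmetric coefficient tensor of $\Theta$, so that $\|\Theta\|^2=d!\,\|\vartheta\|^2$. By Schur–Weyl duality, $\operatorname{Av}$ projects each $\vartheta(c,\cdot,\cdot)$ onto the span of the indicator tensors above.

The Gram matrix of these tensors is nonnegative, with diagonal $N^d$ and row sums $N(N+1)\cdots(N+d-1)\le\frac32N^d$. It is therefore at least $\frac12N^dI$. If $v(c,\pi)$ is the pairing of $\vartheta(c,\cdot,\cdot)$ with the indicator for $\pi$, then
$$\|\operatorname{Av}\Theta\|^2\le2\,d!\,N^{-d}\sum_{c,\pi}|v(c,\pi)|^2 .$$
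The number $v(c,\pi)$ depends only on the monomial $y(c,\pi)$. By the orbit–stabiliser theorem, a monomial $\mathsf y$ arises from $d!/\|\mathsf y\|^2$ pairs $(c,\pi)$. So the right side equals $2\|\Xi\Theta\|^2$, which proves (11).

**Step 2: connected terms.** The series $\log\tilde\Phi$ is a sum of three kinds of *blocks*:

- *edge blocks*: monomials of degree $m\ge3$ in $w^c_{ab},w^c_{ba}$, summed over two labels $a<b$;
- *loop blocks*: monomials of degree $m\ge3$ in $w^c_{aa}$, summed over one label;
- *counterterms*: $N^{-2}w^{c_1}_{ab}w^{c_2}_{ba}w^{c_3}_{a'b'}w^{c_4}_{b'a'}$, summed over four labels.

We have $|\phi_e-1|\le\frac12$ on a ball of radius $1/(CB)$. So the coefficients of the block types of degree $m$ have absolute sum at most $(CB)^m$.

A term of $\Xi\tilde\Phi$ consists of a list of blocks and a permutation $\pi$ of their factors. Join two blocks if $\pi$ maps a factor of one to a factor of the other. The sum over labels factorises over connected components. By the exponential formula, $\log\Xi\tilde\Phi$ is the sum of the connected terms.

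Consider a connected term of degree $d$ with $n$ blocks. Let $n_3$ count its cubic edge blocks and $n_\circ$ its loop blocks. Let $i$ be the number of labels minus the number of classes generated by the relations $b_j=a_{\pi(j)}$.

Connectedness gives $i\ge n-1$. A label alone in its class must occur equally often as a first and as a second index. Neither label of a cubic edge block does so, and therefore $i\ge n_3$.

The sum over labels, together with all explicit powers of $N$, is at most $N$ to the power
$$\sum_{\rm edge}(2-\tfrac m2)+\sum_{\rm loop}(1-\tfrac m2)-i\ \le\ -\frac E2,\qquad\text{where } E:=i+n_\circ+\sum_{\rm blocks}(m-4)_+ .$$
If $E\ge1$, then $d\le4n+\sum(m-4)_+\le4E+4\le8E$. Let $\mathcal R$ be the sum of the connected terms with $E\ge1$, and let $\|\cdot\|_1$ denote the sum of the absolute values of the coefficients. We obtain
$$\|\mathcal R^{[d]}\|_1\le d!\,(CB)^dN^{-d/16}.\tag{12}$$

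**Step 3: leading terms.** If $E=0$, the term is a single counterterm or a single quartic edge block, with no labels identified. Put $\mathbf y=(y_{11}/\sqrt2,\,y_{22}/\sqrt2,\,y_{12})$. The counterterms contribute $-\frac12\mathbf y^T\mathcal M_+\mathbf y$.

The contributing part of $\log\phi_e$ is
$$\tfrac14\sum\kappa(\chi^{c_1},\chi^{c_2},\bar\chi^{c_3},\bar\chi^{c_4})\,w^{c_1}_{ba}w^{c_2}_{ba}w^{c_3}_{ab}w^{c_4}_{ab},$$
where $\kappa$ is the joint cumulant for the law of Lemma 4. Summing over $a<b$ and applying $\Xi$ replaces this monomial by
$$\tfrac{N-1}{2N}\big(y_{c_1c_3}y_{c_2c_4}+y_{c_1c_4}y_{c_2c_3}+y_{c_1c_3c_2c_4}+y_{c_1c_4c_2c_3}\big).$$
For real symmetric $Y$ we have $\sum\kappa\,Y_{c_1c_3}Y_{c_2c_4}=\operatorname{Var}(\chi^*Y\chi)-\operatorname{tr}Y^2$. So the terms with two factors $y$ converge to $\frac12\mathbf y^T\mathcal M\mathbf y$.

Thus $\Xi\tilde\Phi=e^{\mathcal Q}e^{\mathcal R}$, where
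$$\mathcal Q=-\tfrac12\mathbf y^T(\mathcal M_-+o(1))\mathbf y+\sum_{|\omega|=4}O(1)\,y_\omega .$$

**Step 4: summation.** Choose $\varrho<1$ with $\|\mathcal M_-\|<\varrho^4$. A Gaussian integral shows that $e^{\mathcal Q/\varrho^4}$ has bounded norm. Hence $\|(e^{\mathcal Q})^{[d]}\|\le C\varrho^d$.

By (12), $\|(e^{\mathcal R})^{[j]}\|_1\le(CBDN^{-1/16})^j$ for $j\le D$. As long as the total degree stays at most $D$, multiplication by any $y_\omega$ has norm at most $\sqrt D$. So for $d\le D$,
$$\|\Xi\tilde\Phi^{[d]}\|\le C\sum_{j\le d}\varrho^{d-j}\big(CBD^{3/2}N^{-1/16}\big)^j\le C'\varrho^d,$$
because $BD^{3/2}N^{-1/16}\to0$. Now apply (11). ∎

## 6. A comparison formula

For real $s$ with $|s|\le\sqrt N$, let $\Lambda_s=(I+Y_s/N)^{1/2}$ act on the pair $(h^1,h^2)$. Let $\mathbb P_s$ be the law of $\Lambda_sg$.

**Lemma 10.** Suppose that $\|\Theta^{[d]}\|\le C_0\varrho^d$ for all $d$, that $\varrho<\varrho'<1$, and that $|s|\le\sqrt N$. With $C=C(\varrho,\varrho')$:

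(a) For complex $s$, $\ \|(\Theta e^{s\cdot\mathbf p})^{[d]}\|\le2C_0e^{C|s|^2}\varrho'^{\,d}$.

(b) For real $s$ and bounded $F$, $\ |\langle\Theta e^{s\cdot\mathbf p},F\rangle|\le CC_0\|F\|_{L^2(\mathbb P_s)}$.

*Proof.* (a) We have $s\cdot\mathbf p=\frac12w^T\mathsf Qw$ for a symmetric matrix $\mathsf Q$ of size $2N^2$ and norm $O(|s|/N)$. Hence
$$\|e^{s\cdot\mathbf p}\|^2=\det(I-\mathsf Q\mathsf Q^*)^{-1/2}\le e^{C|s|^2}.$$
Rescaling $w$ gives $\|(e^{s\cdot\mathbf p})^{[j]}\|\le\lambda^{-j}e^{C\lambda^4|s|^2}$ for every fixed $\lambda$.

Symmetrising a tensor does not increase its norm. So homogeneous polynomials of degrees $d-j$ and $j$ satisfy
$$\|\Theta_1\Theta_2\|^2\le\binom dj\|\Theta_1\|^2\|\Theta_2\|^2 .$$
Use $\binom dj\le x^{-(d-j)}(1-x)^{-j}$ with $x=(\varrho/\varrho')^2$, take $\lambda$ large, and sum over $j$.

(b) Pushing a measure forward by $\Lambda_s$ changes its Bargmann transform from $\Theta(w)$ to $\Theta(\Lambda_sw)e^{s\cdot\mathbf p(w)}$. Therefore
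$$\langle\Theta e^{s\cdot\mathbf p},F\rangle=\langle\Theta\circ\Lambda_s^{-1},F\circ\Lambda_s\rangle .$$
Moreover $\|\Theta\circ\Lambda_s^{-1}\|\le C_0\sum_d(\varrho\|\Lambda_s^{-1}\|)^d\le CC_0$. ∎

The $D$-point Gauss–Hermite quadrature law is supported in $[-2\sqrt D,2\sqrt D]$. It has the standard Gaussian moments up to order $2D-1$, and all its even moments are at most the Gaussian ones. Let $\varpi$ be the law of $\mathcal M_+^{1/2}$ applied to three independent variables with this law. For some $c>0$,
$$\int e^{c|s|^2}\,\varpi(ds)\le C.\tag{13}$$

**Proposition 11.** For every $k$-statistic $F$,
$$\mathbb EF=\int\langle\Psi e^{s\cdot\mathbf p},F\rangle\,\varpi(ds)+O(N^{k+2-K}).$$

*Proof.* For complex $|x|<2$, define the holomorphic functions
$$\psi_1(x)=\sum_{d\le D}x^d\langle\Phi^{[d]},F\rangle,\qquad \psi_2(x)=\int\big\langle\Psi(x\,\cdot)\,e^{x^2s\cdot\mathbf p},F\big\rangle\,\varpi(ds).$$
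Up to order $x^D$, the integral of $e^{x^2s\cdot\mathbf p}$ equals $e^{x^4\mathbf p^T\mathcal M_+\mathbf p/2}$. Since $F$ and $\mathbf p$ are invariant, $\psi_1-\psi_2$ vanishes at $0$ to order greater than $D$.

Let $\mathcal D=\{|x|<1+\eta,\ |\operatorname{Im}x|<\eta\}$, with $\eta$ small and fixed. By (7) and Proposition 8, $|\psi_1|\le N^{2d_0}$ on $\mathcal D$.

For $\psi_2$, use Proposition 9. Apply Lemma 10(a) to $i\operatorname{Im}(x^2)s$, and then Lemma 10(b) to $\operatorname{Re}(x^2)s$. On $\mathcal D$ this bounds the integrand by $CN^ke^{C\eta^2|s|^2}$, with $C$ independent of small $\eta$. By (13), $|\psi_2|\le CN^k$ on $\mathcal D$ once $\eta$ is small enough.

Let $\varphi$ map $\mathcal D$ conformally onto the unit disc, with $\varphi(0)=0$. The Schwarz lemma gives
$$|\psi_1(1)-\psi_2(1)|\le2N^{2d_0}|\varphi(1)|^D .$$
Since $d_0\log N=o(D)$, this is smaller than any negative power of $N$. Combine this with (5) and Proposition 8. ∎

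## 7. Gaussian estimates

Under $\mathbb P_0$, the eigenvalues form a determinantal process whose kernel $\mathsf K$ is an orthogonal projection of rank $N$ [1, §3]. The same is true under $\mathbb P_s$. Indeed, after a rotation of the pair $(g^1,g^2)$, the matrix $X(\Lambda_sg)$ is a complex multiple of an elliptic Ginibre matrix.

For such a process, put $[f]=\|[\mathsf K,f]\|_{\rm HS}$. Then
$$[f]^2=\iint|f(z)-f(z')|^2|\mathsf K(z,z')|^2=2\operatorname{Var}\Sigma f.\tag{14}$$

**Lemma 12** (cf. [12, 13]). For $n\ge2$ and bounded $f_1,\dots,f_n$, the joint cumulant satisfies
$$|\kappa(\Sigma f_1,\dots,\Sigma f_n)|\le C_n\sum_{i<j}[f_i][f_j]\prod_{l\ne i,j}\|f_l\|_\infty .$$

*Proof.* By Soshnikov's formula [12], the cumulant equals
$$\sum_l\frac{(-1)^{l-1}}l\sum_{(I_1,\dots,I_l)}\operatorname{Tr}\big(\mathsf Kf_{I_1}\mathsf K\cdots\mathsf Kf_{I_l}\mathsf K\big).$$
The inner sum runs over ordered partitions of $\{1,\dots,n\}$, and $f_I=\prod_{i\in I}f_i$. Taking all $f_i=1$ shows that the coefficients sum to zero.

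Delete the inner projections one at a time. This turns every trace into $\operatorname{Tr}\mathsf Kf_1\cdots f_n\mathsf K$. Each error contains a factor $\mathsf Kf_I(1-\mathsf K)f_{I'}\mathsf K$ with $I,I'$ disjoint, whose trace norm is at most $[f_I][f_{I'}]$. The Leibniz rule for commutators completes the proof. ∎

**Lemma 13.** If $|f|\le1$ and $s$ is real with $|s|\le\sqrt N$, then
$$\|\Sigma f-\mathbb E_0\Sigma f\|_{L^p(\mathbb P_s)}\le C_pe^{C|s|}\sqrt{1+\operatorname{Var}_0\Sigma f}.$$

*Proof.* For $0\le x\le1$, let $M_x$ and $V_x$ be the mean and variance of $\Sigma f$ under $\mathbb P_{xs}$. Lemma 12 gives $\|\Sigma f-M_x\|_{L^p(\mathbb P_{xs})}\le C_p\sqrt{1+V_x}$.

The $x$-derivative of the log-density of $\mathbb P_{xs}$ has mean zero and variance
$$\tfrac12\operatorname{tr}\big[((I+xY_s/N)^{-1}Y_s)^2\big]\le C|s|^2 .$$
By Cauchy–Schwarz, $|M_x'|\le C|s|\sqrt{V_x}$ and $|V_x'|\le C|s|(1+V_x)$. Apply Grönwall's inequality. ∎

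For the rest of this section we work under $\mathbb P_0$, with $\xi\to\infty$. By (1) and (2),
$$V\to\infty,\qquad V\ge N(1-e^{-\Gamma}),\qquad \ell_N(\xi)=o(N).$$

Put $H^c=h^c/\sqrt N$, and use the planar coordinates
$$u=\sqrt{2/(1+\tau)}\,\operatorname{Re}z,\qquad v=\sqrt{2/(1-\tau)}\,\operatorname{Im}z .$$
Both $\Sigma u=\operatorname{Tr}H^1$ and $\Sigma v=\operatorname{Tr}H^2$ have variance $1$. So (14) gives, for functions $q(u,v)$,
$$[q]\le2\operatorname{Lip}(q).\tag{15}$$

**Lemma 14.** For fixed $q\in C_c^\infty(\mathbb R^2)$, $\ \operatorname{Cov}(\zeta,\Sigma q(u,v))\to0$.

*Proof.* By Fourier inversion, (15) and dominated convergence, it suffices to treat a fixed plane wave in $(u,v)$. Such a wave is $e_{\nu'}$, where $\xi(\nu')=O(1)$ and $\Gamma(\nu')=O(1/N)$.

Let $\mathsf K_\infty$ be the projection onto the closed span of all the weighted planar Hermite polynomials. Then $\mathsf K$ projects onto the first $N$ of them. Let $\mathsf a$ be the standard annihilation operator in this basis. The Laguerre formula [1, Proposition 3.2], in operator form, is
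$$\mathsf K_\infty e_\nu\mathsf K_\infty=e^{-\Gamma(\nu)/2}W_\nu,\qquad W_\nu=e^{\beta\mathsf a^*-\bar\beta\mathsf a},\qquad\beta=\frac{i(\bar\nu+\tau\nu)}{2\sqrt N}.$$
The Weyl relation gives
$$\mathsf K_\infty e_\nu\mathsf K_\infty e_{\nu'}\mathsf K_\infty=e^{\varepsilon}\,\mathsf K_\infty e_{\nu+\nu'}\mathsf K_\infty,\qquad|\varepsilon|=\sqrt{\Gamma(\nu)\Gamma(\nu')}\le C\sqrt{\Gamma/N}.$$
So the bilinear covariance of $Z$ and $\Sigma e_{\nu'}$ is
$$\operatorname{Tr}\mathsf Ke_\nu(1-\mathsf K)e_{\nu'}\mathsf K=(1-e^\varepsilon)M(\nu+\nu')+\operatorname{Tr}\mathsf Ke_\nu(\mathsf K_\infty-\mathsf K)e_{\nu'}\mathsf K .$$

Since $\xi(\nu+\nu')\to\infty$, the first term has modulus at most
$$|\varepsilon|\,e^{2|\varepsilon|-\Gamma/2}\,o(N)=o\big(\sqrt{N\min(\Gamma,1)}\big)=o(\sqrt V).$$
The second term is bounded by the trace norm of $[\mathsf K,W_{\nu'}]$. By Duhamel's formula, this is at most the trace norm of $[\mathsf K,\beta'\mathsf a^*-\bar\beta'\mathsf a]$, which equals $2\xi(\nu')=O(1)$. ∎

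**Proposition 15.** Fix $d$ and a polynomial $Q$. Let $L_N(h)$ be invariant polynomials of degree at most $d$, with $\mathbb E_0L_N=0$ and $\mathbb E_0|L_N|^2\le C$. Then $\mathbb E_0[L_NQ(\zeta,\bar\zeta)]\to0$.

*Proof.* **Step 1: reduction.** By Schur–Weyl duality, $L_N$ is a polynomial of degree at most $d$ in the centred traces of the cyclic words in $H^1,H^2$ of length at most $d$. By the genus expansion, these traces converge with all moments to a Gaussian family [14].

This family is nondegenerate. Indeed, the top-degree part of the Bargmann transform of $\operatorname{Tr}\omega(H)$ is $N^{-|\omega|/2}\operatorname{Tr}\omega(w)$. By Wick's formula these parts are asymptotically orthogonal, with squared norms tending to $o_\omega$. So $L_N$ has bounded coefficients as a polynomial in the centred traces.

All moments of $\zeta$ are bounded, by Lemma 12. It therefore suffices to prove independence in every subsequential limit of $(\zeta',Y)$. Here $\zeta'$ is any fixed real linear combination of $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$, and $Y$ is the centred trace of any fixed self-adjoint polynomial in $H^1,H^2$.

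**Step 2: conditioning on the eigenvalues.** Order the eigenvalues uniformly at random. In the Schur decomposition, $X$ is unitarily equivalent to $\operatorname{diag}(z)+\sqrt{1-\tau^2}\,\mathsf T$. The matrix $\mathsf T$ is strictly upper triangular and independent of $z$, with independent complex Gaussian entries of variance $1/N$. In this basis,
$$H^1=\operatorname{diag}(u_j)+\sqrt{\tfrac{1-\tau}2}(\mathsf T+\mathsf T^*),\qquad H^2=\operatorname{diag}(v_j)-i\sqrt{\tfrac{1+\tau}2}(\mathsf T-\mathsf T^*).$$

Let $c_n$ be the $n$-th conditional cumulant of $Y$ given $z$. It is a polynomial of bounded degree in the pairs $(u_j,v_j)$. It is symmetric, because the ordering is random.

On the cube $[-1,1]^{2N}$ we have $c_1=O(N)$, and $c_n=O(1)$ for $n\ge2$. This follows from the Gaussian $L^p$ Poincaré inequality and the boundedness of the moments of $\|\mathsf T\|$. The latter holds because $\mathsf T$ is a conditional expectation of a Ginibre matrix.

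Write $c_1/N$ and $c_n$, $n\ge2$, as polynomials of bounded degree in finitely many empirical moments $\mu_{ab}=N^{-1}\Sigma u^av^b$, $a+b\ge1$. As $N\to\infty$, the image of the cube under $\mu$ converges in Hausdorff distance to a convex body with nonempty interior. So these polynomials have bounded coefficients.

We have $|u_j|\le\|H^1\|$ and $|v_j|\le\|H^2\|$. Cutting a polynomial test function off outside $[-3,3]^2$ therefore causes an exponentially small error. Lemma 12 and (15) now give $\mu-\mathbb E_0\mu=O(1/N)$ in every $L^p$.

Expand about $\mathbb E_0\mu$ and pass to a subsequence. For a fixed real $q\in C_c^\infty$, we obtain in every $L^p$
$$c_1=\Sigma q-\mathbb E_0\Sigma q+o(1),\qquad c_n=\mathbb E_0c_n+o(1)\quad(n\ge2).$$
By the law of total cumulance, each joint cumulant of $(\zeta',Y)$ that contains $\zeta'$ equals the corresponding cumulant of $(\zeta',\Sigma q)$, up to $o(1)$.

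By Lemma 14, the covariance tends to zero. By Lemma 12 and (15), every cumulant of $(\zeta',\Sigma q)$ with at least three copies of $\zeta'$ is $O(V^{-1/2})$.

**Step 3: the remaining cumulants.** In a subsequential limit both marginals are Gaussian. So $\mathcal L(x,y)=\log\mathbb Ee^{x\zeta'+yY}$ is finite, real analytic and convex on $\mathbb R^2$. By Step 2,
$$\mathcal L(x,y)=\lambda_0(y)+x\lambda_1(y)+x^2\lambda_2(y),\qquad\lambda_1(0)=\lambda_1'(0)=0 .$$

For $p>1$, Hölder's inequality gives $\mathcal L(x,y)\le p^{-1}\mathcal L(px,y')+C(p,y,y')$. Letting $x\to\infty$ and then $p\downarrow1$ yields $\lambda_2(y)\le\lambda_2(y')$ for all $y,y'$. Thus $\lambda_2$ is constant.

Convexity in $y$ now gives $\lambda_0''+x\lambda_1''\ge0$ for all real $x$. Hence $\lambda_1''=0$, and so $\lambda_1=0$. The moment generating function factorises, which proves independence. ∎

## 8. Proofs of the main results

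Let $|f|\le1$. A polynomial of degree $n$ with bounded coefficients in $\Sigma f-\mathbb E_0\Sigma f$ and its conjugate is a combination of a constant and of $k$-statistics, $k\le n$, with coefficients $O(N^n)$. For such a polynomial $F$, Proposition 11 with $K=2n+3$ and the identity $\Psi(0)=1$ give
$$\mathbb EF=\int\langle\Psi e^{s\cdot\mathbf p},F\rangle\,\varpi(ds)+O(1/N).\tag{16}$$

**Proof of Theorem 2.** We may assume that $p$ is even and $N$ is large. Apply (16) to $F=|\Sigma f-\mathbb E_0\Sigma f|^p$. By Proposition 9 and Lemmas 10(b) and 13, the integrand is at most $Ce^{C|s|}(1+\operatorname{Var}_0\Sigma f)^{p/2}$. Integrate using (13). ∎

**Proof of Theorem 1.** Apply (16) to $F=Q(\zeta,\bar\zeta)$. As before, the integrand is at most $Ce^{C|s|}$. By (13), the contribution of $|s|>s_0$ tends to zero as $s_0\to\infty$, uniformly in $N$.

For $|s|\le s_0$, write
$$\langle\Psi e^{s\cdot\mathbf p},F\rangle=\mathbb E_0F+\sum_{d\ge1}\big\langle(\Psi e^{s\cdot\mathbf p})^{[d]},F\big\rangle .$$
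By Lemma 10(a), this series is dominated by a geometric series independent of $N$. Each $(\Psi e^{s\cdot\mathbf p})^{[d]}$ is the transform of a centred invariant polynomial of degree $d$ with bounded norm. Proposition 15 applies to arbitrary sequences, so each term tends to zero uniformly in $|s|\le s_0$. This proves (3).

By Lemma 12, the cumulants of $\zeta$ of order at least three tend to zero under $\mathbb P_0$. By (3) they also do so under $\mathbb P$, so every limit law is Gaussian.

Taking $Q=\zeta$ and $Q=|\zeta|^2$ gives $\mathbb EZ=M+o(\sqrt V)$ and $\operatorname{Var}Z\sim V$. Hence $\mathcal F\sim M^2+V$, and (1) and (2) give (4). ∎

**Proof of Corollary 3.** For $\tau=0$ we have $|\mathsf K_\infty(z,z')|^2=\pi^{-2}N^2e^{-N|z-z'|^2}$. A Poisson tail bound shows that $\|\mathbf 1_\Omega(\mathsf K_\infty-\mathsf K)\|_{\rm HS}$ is exponentially small, uniformly over $\Omega\subset\{|z|\le1-\delta\}$. Since $|\Omega\,\triangle\,(\Omega+z)|\le|z|\operatorname{Per}\Omega$, formula (14) gives
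$$\operatorname{Var}_0\Sigma\mathbf 1_\Omega\le\frac{N^2}{\pi^2}\int|\Omega\,\triangle\,(\Omega+z)|\,e^{-N|z|^2}\,d^2z+o(1)\le C\sqrt N\operatorname{Per}\Omega+o(1).$$
Apply Theorem 2 with $p=2$. ∎
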